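\documentclass[11pt]{amsart}

\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\gb}{\mathfrak{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\dr}{\partial}
\newcommand{\la}{\langle}
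\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[A Hopf formula for general spin glasses]{A Hopf formula for spin glasses with arbitrary covariance and reference measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a variational formula, with a polynomial rate of convergence, for the enriched free energy of vector spin glasses with bounded i.i.d.\ spins. The covariance function need not be convex. We then extend the formula to arbitrary reference measures. Both results come from a new concavity property of Gaussian maxima as functions of the covariance. We also show that, contrary to a conjecture, the limit free energy is not always the viscosity solution of the associated Hamilton--Jacobi equation.
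\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $D\ge1$. We write $a\cdot b$ for the entrywise scalar product of two matrices, $|a|$ for the associated norm, and $S^D_+$ for the cone of positive semidefinite $D\times D$ matrices. Given $\beta_k\in S_+^{D^k}$ with $\sum_k k^2|\beta_k|<\infty$, set
\[
\xi(a):=\sum_{k\ge1}\beta_k\cdot a^{\otimes k}\quad(a\in\R^{D\times D},\ |a|\le1),\qquad L:=\sum_{k\ge1}k|\beta_k|.
\]
On the ball $\B_N:=\{\si\in\R^{D\times N}:|\si|^2\le N\}$, consider a centered Gaussian field $H_N$ such that
\[
\E[H_N(\si)H_N(\tau)]=N\xi\bigl(N^{-1}\si\tau^\top\bigr).
\]
The mixed $p$-spin models correspond to $D=1$. For $D\ge2$, the function $\xi$ need not be convex on $S^D_+$, as the bipartite model shows.

Let $\QQ$ be the set of bounded right-continuous paths $q:[0,1)\to S^D_+$ with increments in $S^D_+$, extended by $q(1):=q(1-)$, and let $\QQ(c):=\{q\in\QQ:|q(1)|\le c\}$. Let $\mathfrak R$ be the Ruelle probability cascade whose overlap is uniform on $[0,1]$. Given $\mathfrak R$, let $z^q(\alpha)\in\R^{D\times N}$ be a centered Gaussian process whose columns are independent with covariance $q(\alpha\cdot\alpha')$. The enriched free energy of a finite measure $P$ on $\B_N$ is
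\begin{multline*}
F_N(t,q;P):=\frac1N\E\log\iint\exp\Bigl(\sqrt t H_N(\si)+\si\cdot z^q(\alpha)\\
-\frac{Nt}2\xi(N^{-1}\si\si^\top)-\frac12\si\cdot q(1)\si\Bigr)\,\d P(\si)\,\d\mathfrak R(\alpha),
\end{multline*}
with the value $-\infty$ if $P=0$.

Let $P_1$ be a probability measure on $\B_1$, and let $\psi:=F_1(0,\cdot\,;P_1)$. For mixed $p$-spin models, Mourrat and Panchenko \cite{MP} extended the Parisi formula \cite{Parisi,Guerra,Talagrand,Pbook} to
\begin{equation}\label{e.MP}
\lim_{N\to\infty}F_N(t,q;P_1^{\otimes N})=\inf_{q'\in\QQ}\Bigl\{\psi(q')+\frac t2\int_0^1\xi^*\Bigl(\frac{q'-q}t\Bigr)\Bigr\},
\end{equation}
where $\xi^*$ is the convex dual of $\xi$ on $\R_+$. The right side is the Hopf--Lax solution of
\begin{equation}\label{e.hj}
2\dr_tf+\int_0^1\xi(-2\dr_qf)=0,\qquad f(0,\cdot)=\psi.
\end{equation}
This result uses the convexity of $\xi$ and the product form of the reference measure. Our aim is to find a variational formula that requires neither.

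For a function $g$ on $\QQ$, define
\begin{equation}\label{e.hopf}
\HH_tg(q):=\inf_{p\in\QQ(1)}\ \sup_{\kappa\in\QQ(L)}\Bigl\{g(q+t\kappa)+\frac t2\int_0^1\bigl(p\cdot\kappa-\xi(p)\bigr)\Bigr\}.
\end{equation}
This is a version of the Hopf formula. For a probability measure $\rho$ on $\B_1$, define
\[
\psi_\rho(q):=\inf_\lambda\Bigl\{F_1(0,q;e^\lambda P_1)-\int\lambda\,\d\rho\Bigr\}\in[-\infty,\infty),
\]
where $\lambda$ ranges over the bounded Borel functions on $\B_1$.

\begin{theorem}\label{t.main}
For every $t>0$ and $q\in\QQ$, there exists $C=C(D,\xi,t,q)$ such that, for every $P_1$ and $N$,
\[
\Bigl|F_N(t,q;P_1^{\otimes N})-\sup_\rho\HH_t\psi_\rho(q)\Bigr|\le CN^{-\frac1{2D+3}}.
\]
\end{theorem}

In particular, the convergence in \eqref{e.MP} holds at rate $N^{-1/5}$. The self-overlap term in the exponent can be removed at no cost.

\begin{corollary}\label{c.soft}
For every $P_1$,
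\[
\lim_{N\to\infty}\frac1N\E\log\int e^{H_N}\,\d P_1^{\otimes N}=\sup_\rho\Bigl\{\HH_1\psi_\rho(0)+\frac12\xi\Bigl(\int\tau\tau^\top\,\d\rho(\tau)\Bigr)\Bigr\}.
\]
\end{corollary}

Let us compare Theorem~\ref{t.main} with earlier work. Convex vector models were treated in \cite{Pvec,CM}. For general $\xi$, the viscosity solution of \eqref{e.hj} is an upper bound on the limit \cite{M21,M23,CX}, the limit exists \cite{Ho2}, and it is a critical value of an explicit functional \cite{CM}. The closest result to ours is due to Chen, Ho and Issa \cite{CHI}. Up to conventions, they introduced the functions $\psi_\rho$ and proved that the limit is the supremum over $\rho$ of the viscosity solutions started from $\psi_\rho$. Their theorem gives no variational formula for these solutions. For non-convex $\xi$, such formulas have been found for particular spin distributions, namely centered Ising spins \cite{CIM} (see also \cite{Ho1}), Ising spins in an external field \cite{BM}, and spherical spins \cite{CMs,Chen}. It was Boursier and Mourrat \cite{BM} who discovered, for Ising spins, that fixing the magnetization makes the initial condition concave (in our sign convention). Theorem~\ref{t.main} covers every bounded spin distribution, after rescaling.

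Our second goal is to dispense with the product structure. We call $P$ \emph{homogeneous} if it is invariant under a closed subgroup of $O(N)$, acting by $\si\mapsto\si O$, and is carried by one orbit. Examples are the uniform measures on a sphere, on the configurations with a given empirical measure, and on any binary linear code in $\{\pm1\}^N$. We write
\[
\mathsf H_N(t,q;P):=\HH_t\bigl[F_N(0,\cdot\,;P)\bigr](q).
\]
This quantity depends on $P$ only through free energies of Gaussian fields that are linear in $\si$.

\begin{theorem}\label{t.general}
Let $t>0$ and $q\in\QQ$.

\textup{(i)} If $P\ne0$ is homogeneous, then $F_N(\cdot,\cdot\,;P)$ is jointly concave on $\R_+\times\QQ$, and
\[
|F_N(t,q;P)-\mathsf H_N(t,q;P)|\le C(D,\xi,t,q)\,N^{-1/5}.
\]

\textup{(ii)} With $P$ ranging over all probability measures on $\B_N$, and $(A_1,\ldots,A_k)$ over all Borel partitions of $\B_N$ (empty sets allowed),
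\[
\lim_{k\to\infty}\limsup_{N\to\infty}\ \sup_P\ \Bigl|F_N(t,q;P)-\inf_{A_1,\ldots,A_k}\ \max_{j\le k}\ \mathsf H_N(t,q;P|_{A_j})\Bigr|=0.
\]
\end{theorem}

If $\xi$ is convex on $\{a\in S^D_+:|a|\le1\}$, which is always so for $D=1$, then we prove that both theorems also hold with $\HH_t$ replaced by the Hopf--Lax operator
\[
\LL_tg(q):=\inf_{p\in\QQ(1)}\Bigl\{g\bigl(q+t\nabla\xi(p)\bigr)+\frac t2\int_0^1\bigl(p\cdot\nabla\xi(p)-\xi(p)\bigr)\Bigr\}.
\]
Thus the Parisi formula is valid for every reference measure, provided that the order parameter is allowed to vary from one piece of the configuration space to another. The partition is needed even for $\xi(a)=a^2$; see Subsection~\ref{s.two}.

The main new ingredient is the following fact, which does not refer to spin glasses.

\begin{theorem}\label{t.concave}
Let $Y$ be a log-concave random vector in $\R^n$ and let $w\in\R^n$ be a probability vector. For $\CC\in S^n_+$, let $G^\CC$ be a centered Gaussian vector with covariance $\CC$, independent of $Y$. Then
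\[
\WW(\CC):=\inf_{a\in\R^n}\Bigl\{\E\max_{i\le n}\bigl(a_i+Y_i+G^\CC_i\bigr)-a\cdot w\Bigr\}
\]
is a concave function on $S^n_+$.
\end{theorem}

The infimum over $a$ forces the maximizing index to have law $w$. The proof is an application of the $L^2$ method of H\"ormander and Demailly \cite{Hormander,Demailly} to real two-forms in a Hessian metric; real versions of this method were developed in \cite{Lagerberg}. Our other tool is a concentration estimate for the overlap, conditionally on one replica. Its idea, which is to apply the Brascamp--Lieb inequality to the disorder given the sampled configuration, is due to Aronow and Lopatto \cite{AL}. So is the use of a transitive symmetry to remove the conditioning. This method was developed in \cite{Ho2,BM,CHI}, where the decomposition according to the empirical measure also appears. We prove the variant that we need, and make no attempt to optimize exponents.

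Finally, one may ask whether the supremum over $\rho$ can be moved into the initial condition, as happens in \eqref{e.MP}. The conjecture that the limit is always the viscosity solution of \eqref{e.hj} originates in \cite{M19,M21}. It is stated as an open problem, in the present generality and at $q=0$, in \cite[Conjecture~1.2]{CHI}. We show that it is false.

\begin{theorem}\label{t.counter}
There exist $D$, a cubic polynomial $\xi$, a finitely supported $P_1$ and $t>0$ such that the viscosity solution $f$ of \eqref{e.hj} satisfies
$\lim_{N\to\infty}F_N(t,0;P_1^{\otimes N})<f(t,0)$.
\end{theorem}

The example has large $D$. It does not decide the conjecture for the bipartite model with biased Ising spins.

\subsection*{Organization of the paper.}
In Section~\ref{s.setup} we discretize the cascade and state the two propositions on which the argument rests. Section~\ref{s.hopf} deduces from them Theorem~\ref{t.general}(i), Theorem~\ref{t.main} and Corollary~\ref{c.soft}. The first proposition is proved in Section~\ref{s.concave}, together with Theorem~\ref{t.concave}, and the second in Section~\ref{s.conc}. Theorem~\ref{t.general}(ii) is proved in Section~\ref{s.general}, and Theorem~\ref{t.counter} in Section~\ref{s.counter}.

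\section{Concavity and concentration}\label{s.setup}

We fix $t>0$ and $q\in\QQ$. Constants denoted by $C$ depend only on $D$, $t$, $q$ and an upper bound on $\sum k^2|\beta_k|$. On the unit ball, $|\xi|$ and $|\nabla\xi|$ are bounded by $L$, and $|\nabla^2\xi|\le C$. Since tensor products preserve positive semidefiniteness,
\begin{equation}\label{e.proper}
0\le a\le b\quad\Longrightarrow\quad0\le\nabla\xi(a)\le\nabla\xi(b).
\end{equation}
The usual Gaussian interpolation (see \cite[Lemma~2.1]{CHI}) shows that $F_N(t,\cdot\,;P)$ is $\frac12$-Lipschitz for the $L^1$ norm. It also shows that $F_N$ is continuous in $\xi$ for the uniform norm, uniformly in $P$. All our bounds are uniform over truncations of the series defining $\xi$, with $L$ kept fixed. We may therefore assume that $\xi$ is a polynomial, and write $H_N(\si)=g\cdot\phi(\si)$ with $g$ a finite-dimensional standard Gaussian vector.

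Let $J\ge1$ be an integer, $K:=J^2+1$ and $\zeta_l:=l/K$. For a sequence $(a_l)_{1\le l<K}$, we write $\la a\ra:=K^{-1}\sum_{l=1}^{K-1}a_l$. Let $\Theta$ be the convex cone of parameters $\theta=(s,r)$, where $s\ge0$ and $r=(r_l)_{1\le l<K}$ satisfies $\Delta_l:=r_l-r_{l-1}\in S^D_+$, with $r_0:=0$. Let $z_1,\ldots,z_{K-1}$ be independent standard Gaussian elements of $\R^{D\times N}$, and set
\begin{align*}
y_1&:=(g,z_1),&x_1(\si)&:=\bigl(\sqrt s\,\phi(\si),\Delta_1^{1/2}\si\bigr),\\
y_l&:=z_l,&x_l(\si)&:=\Delta_l^{1/2}\si\qquad(2\le l<K).
\end{align*}
With $x=(x_l)$ and $y=(y_l)$, define
\[
X_K:=x(\si)\cdot y-\tfrac12|x(\si)|^2,\qquad X_{K-1}:=\log\int e^{X_K}\,\d P,\qquad X_{l-1}:=\frac1{\zeta_l}\log\E_{y_l}e^{\zeta_lX_l}
\]
for $1\le l<K$, and let $\FF(\theta;P)=\FF_N(\theta;P):=X_0/N$. For $l<K$, the function $X_l$ is smooth and convex in $(y_1,\ldots,y_l)$.

For $q'\in\QQ$, let $\hat q':=(q'(l/K))_{1\le l<K}$, and let $\hat\QQ(c)$ be the image of $\QQ(c)$ under this map. We claim that
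\begin{equation}\label{e.discrete}
|F_N(s,q';P)-\FF(s,\hat q';P)|\le C\bigl(s+|q'(1)|\bigr)K^{-1}.
\end{equation}
Indeed, within this error we can replace $q'$ by the step path equal to $0$ on $[0,\zeta_1)$ and to $\hat q'_l$ on $[\zeta_l,\zeta_{l+1})$. By \cite[Theorem~2.9]{Pbook}, we then have $NF_N=\E X$ with $X:=K\log\E_{z_1}e^{X_1/K}$, whereas $N\FF=K\log\E e^{X/K}$. Since $X$ is $\sqrt{sLN}$-Lipschitz in $g$, Gaussian concentration gives \eqref{e.discrete}.

Let $\bP$ be the law on pairs $(y,\si)$ whose density with respect to the product of the Gaussian measure and $P$ is
\begin{equation}\label{e.density}
\prod_{l=1}^Ke^{\zeta_l(X_l-X_{l-1})}=\exp\Bigl(X_K-\frac1K\sum_{l=0}^{K-1}X_l\Bigr).
\end{equation}
We write $\bE$ for its expectation, and $\bE_l$, $\Cov_l$ for the expectation and covariance given $(y_1,\ldots,y_l)$. Conditionally on $(y,\si)$, sample $\si^l$ from the law of $\si$ given $(y_1,\ldots,y_l)$. The pair $(\si,\si^l)$ is exchangeable. Set
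\[
m_l:=\bE_l\si,\qquad R_l:=N^{-1}\si(\si^l)^\top,\qquad\bar p_l:=\bE R_l=N^{-1}\bE[m_lm_l^\top].
\]
Since $(m_l)$ is a martingale, $\bar p=\bar p(\theta)$ belongs to $\hat\QQ(1)$.

We record two elementary facts. First, suppose that $X_K$ is replaced by $X_K+W(y,\si)$, and let $W_l$ be the resulting change in $X_l$. Then $e^{\zeta_lW_{l-1}}=\bE_{l-1}e^{\zeta_lW_l}$. As $\zeta_l\ge1/K$, Jensen's inequality yields
\begin{equation}\label{e.jensen}
W_0\ge K\log\bE e^{W/K}.
\end{equation}
The choice $W=\log\mathbf 1_A$ gives
\begin{equation}\label{e.restrict}
\FF(\theta;P|_A)\ge\FF(\theta;P)+\frac KN\log\bP(\si\in A).
\end{equation}
By \eqref{e.discrete}, it follows that for every partition $(A_1,\ldots,A_k)$,
\begin{equation}\label{e.max}
0\le F_N(t,q;P)-\max_jF_N(t,q;P|_{A_j})\le\frac CK+\frac{K\log k}N.
\end{equation}

Second, we have $\nabla_{y_j}X_l=\bE_lx_j(\si)$ for $j\le l<K$. Integrating by parts in \eqref{e.density}, with $\si$ fixed, we get
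\begin{equation}\label{e.ibp}
\bE[y_j-x_j(\si)\mid\si]=-\frac1K\sum_{l=j}^{K-1}\bE[x_j(\si^l)\mid\si].
\end{equation}
Hence the derivative of $X_0$ along a variation $\dot x$ of $x$ is
\[
\bE[\dot x\cdot(y-x)]=-\frac1K\sum_{l=1}^{K-1}\sum_{j\le l}\bE[\dot x_j(\si)\cdot x_j(\si^l)].
\]
By exchangeability, in the interior of $\Theta$,
\begin{equation}\label{e.deriv}
\dr_s\FF=-\frac12\la\bE\xi(R)\ra,\qquad\dr_{r_l}\FF=-\frac{\bar p_l}{2K}.
\end{equation}
In particular, $\FF$ is Lipschitz in $\theta$, uniformly in $N$ and $P$. If $\pi:\B_N\to\B_N$ moves points by at most $\eta\sqrt N$, the same computation along $(\sqrt u\,x,\sqrt{1-u}\,x\circ\pi)$ gives
\begin{equation}\label{e.move}
|\FF(\theta;P)-\FF(\theta;\pi_\#P)|\le\eta\,(sL+|r_{K-1}|).
\end{equation}
Letting $K\to\infty$, we obtain the analogous bound for $F_N$.

If $P$ is homogeneous, each element of the group preserves the kernels $x_l(\si)\cdot x_l(\tau)$, and so acts by orthogonal maps on the $y_l$. The law of $(\si,\si^l)$ is then invariant under the group. Consequently,
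\begin{equation}\label{e.homog}
\si\text{ has law }P/P(\B_N)\quad\text{and}\quad\bE[R_l\mid\si]=\bar p_l\ \text{ a.s.}
\end{equation}

We can now state the two main steps.

\begin{proposition}\label{p.concave}
If $P$ has finite support $\Sigma$ and $Q$ is a probability measure on $\Sigma$, then
\[
\Gamma(\theta,Q):=\inf_{a\in\R^\Sigma}\Bigl\{\FF(\theta;e^{Na}P)-\int a\,\d Q\Bigr\}
\]
is concave in $\theta\in\Theta$. If $P$ is any homogeneous measure, then $\FF(\cdot\,;P)$ is concave on $\Theta$.
\end{proposition}

\begin{proposition}\label{p.conc}
Let $P\ne0$ be arbitrary, and let $p_l(\si)$ be the symmetric part of $\bE[R_l\mid\si]$. If $\Delta_l\ge(K/N)I$ for every $l$, then
$\la\bE|R-p(\si)|^2\ra\le C/J$.
\end{proposition}

\section{Hopf representation}\label{s.hopf}

In this section we assume Propositions~\ref{p.concave} and~\ref{p.conc}.

\subsection{A criterion}
For $\delta\in(0,1/K]$, set $r^0_l:=q(l/K)+l\delta I$, and
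\[
\theta_0:=(t,r^0),\qquad\Theta_0:=\bigl\{(s,r^0+t\kappa):0\le s\le t,\ \kappa\in\hat\QQ(L)\bigr\}.
\]
The set $\Theta_0$ is compact and convex, and $\Delta_l\ge\delta I$ on it.

\begin{lemma}\label{l.criterion}
Suppose that, for some $\ep>0$,

\textup{(a)} $\la\bE|R-\bar p|^2\ra\le\ep$ at every point of $\Theta_0$ with $s>0$;

\textup{(b)} $\FF(\theta)\le\FF(\theta_0)+\nabla\FF(\theta_0)\cdot(\theta-\theta_0)+\ep$ for every $\theta\in\Theta_0$.

\noindent Then $|F_N(t,q;P)-\mathsf H_N(t,q;P)|\le C(\ep+K^{-1}+K\delta)$. For convex $\xi$, the same holds with $\LL_t$ in place of $\HH_t$.
\end{lemma}

\begin{proof}
For $p\in\hat\QQ(1)$ and $\kappa\in\hat\QQ(L)$, let
\[
\GG(p,\kappa):=\FF(0,r^0+t\kappa)+\frac t2\la p\cdot\kappa-\xi(p)\ra.
\]
The paths in \eqref{e.hopf} have total variation at most $C$. By \eqref{e.discrete} and \eqref{e.deriv}, it is therefore enough to show that $\inf_p\sup_\kappa\GG$ is within $C\ep$ of $\FF(\theta_0)$. By (a), \eqref{e.deriv} and Taylor's formula,
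\begin{equation}\label{e.approx}
|2\dr_s\FF+\la\xi(\bar p)\ra|\le C\ep\qquad\text{on }\Theta_0\cap\{s>0\}.
\end{equation}
Applying (b) at $\theta=(0,r^0+t\kappa)$, we get $\GG(\bar p(\theta_0),\kappa)\le\FF(\theta_0)+C\ep$ for every $\kappa$. This is one of the two inequalities.

For the other, we use an adaptive interpolation in the spirit of \cite{BMac}. Fix $p\in\hat\QQ(1)$ and set
\[
\kappa_l(\theta):=\int_0^1\nabla\xi\bigl((1-v)p_l+v\bar p_l(\theta)\bigr)\,\d v.
\]
By \eqref{e.proper}, we have $\kappa(\theta)\in\hat\QQ(L)$. Moreover, $\xi(\bar p_l)-\bar p_l\cdot\kappa_l=\xi(p_l)-p_l\cdot\kappa_l$. The map $\kappa$ is continuous in the interior of $\Theta$, so Peano's theorem provides a solution of
\[
r'(u)=\kappa(t-u,r(u)),\qquad r(0)=r^0.
\]
It satisfies $r(u)\in r^0+u\hat\QQ(L)$. Hence it exists on $[0,t)$ and extends continuously to $r(t)=r^0+t\kappa^*$, for some $\kappa^*\in\hat\QQ(L)$. By \eqref{e.deriv} and \eqref{e.approx},
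\[
\frac{\d}{\d u}\FF(t-u,r(u))=\frac12\la\xi(p)-p\cdot r'(u)\ra+O(\ep).
\]
Integration gives $\FF(\theta_0)\le\GG(p,\kappa^*)+C\ep$, as required.

If $\xi$ is convex, take instead $r(u)=r^0+u\nabla\xi(p)$. Since $\xi(\bar p_l)-\bar p_l\cdot\nabla\xi(p_l)\ge\xi(p_l)-p_l\cdot\nabla\xi(p_l)$, we find
\[
\FF(\theta_0)-C\ep\le\inf_p\GG(p,\nabla\xi(p))\le\inf_p\sup_\kappa\GG(p,\kappa)\le\FF(\theta_0)+C\ep.\qedhere
\]
\end{proof}

Apart from this lemma, we will only use that $\HH_tg(q)$ is a monotone function of the restriction of $g$ to $q+t\QQ(L)$, that it commutes with the addition of constants, and that $|\HH_t0|\le C$. The operator $\LL_t$ has the same properties, so the convex case needs no further comment.

\subsection{Homogeneous measures}
Take $J=\lceil N^{1/5}\rceil$ and $\delta=K/N$. We may assume that $N$ is large enough that $\delta\le1/K$, since $F_N$ and $\mathsf H_N$ are both within $C$ of $N^{-1}\log P(\B_N)$. For homogeneous $P$, Proposition~\ref{p.conc} and \eqref{e.homog} give (a) with $\ep=C/J$, and Proposition~\ref{p.concave} gives (b). This proves the estimate in Theorem~\ref{t.general}(i). The concavity of $F_N$ follows from that of $\FF$ by letting $K\to\infty$ in \eqref{e.discrete}.

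\subsection{Reduction to finite support}
We turn to Theorem~\ref{t.main}. Keep $J=\lceil N^{1/5}\rceil$ and set $\eta:=N^{-1/(2D+3)}$. Choose a Borel map $\pi:\B_1\to\B_1$ that takes $n\le C\eta^{-D}$ values and moves points by at most $\eta$. Let $P_1':=\pi_\#P_1$, and define $\psi'_\rho$ from $P_1'$. By \eqref{e.move}, replacing $P_1$ by $P_1'$ changes the free energy by at most $C\eta$.

The same is true of the variational formula. Indeed, using functions of the form $\lambda'\circ\pi$, we see that $\psi_\rho\le\psi'_{\pi_\#\rho}+C\eta$ on $q+t\QQ(L)$. Conversely, let $\rho'$ be carried by the support of $P_1'$, since otherwise $\psi'_{\rho'}=-\infty$, and set $\rho:=\sum_\tau\rho'(\tau)P_1(\,\cdot\mid\pi=\tau)$. Given $\lambda$, let $\lambda'(\tau)$ be its mean under $P_1(\,\cdot\mid\pi=\tau)$. Then $\int\lambda\,\d\rho=\int\lambda'\,\d\rho'$, and $\pi_\#(e^\lambda P_1)\ge e^{\lambda'}P_1'$ by Jensen's inequality. Hence $\psi_\rho\ge\psi'_{\rho'}-C\eta$ on $q+t\QQ(L)$.

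We may thus assume that the support $\Sigma$ of $P_1$ has at most $n$ points, and consider only measures $\rho$ on $\Sigma$. Note that
\begin{equation}\label{e.errors}
N^{-1/5}+\frac{Kn\log(N+1)}N+\sqrt{\frac nN}\le C\eta.
\end{equation}

\subsection{Fixing the empirical measure}
Let $T_\nu\subseteq\Sigma^N$ be the set of configurations with empirical measure $\nu$, and let $P^\nu:=P_1^{\otimes N}|_{T_\nu}$. At most $(N+1)^n$ of these measures are nonzero, and they are homogeneous. By \eqref{e.max} and Theorem~\ref{t.general}(i),
\begin{equation}\label{e.types}
\bigl|F_N(t,q;P_1^{\otimes N})-\max_\nu\mathsf H_N(t,q;P^\nu)\bigr|\le C\eta.
\end{equation}
Below, $r$ ranges over $\hat q+t\hat\QQ(L)$. Let $\gamma_\rho(r):=\inf_\lambda\{\FF_1(0,r;e^\lambda P_1)-\int\lambda\,\d\rho\}$. By \eqref{e.discrete}, this is within $C/K$ of $\psi_\rho(q')$ when $r=\hat q'$ and $q'\in q+t\QQ(L)$.

At $s=0$, the recursion factorizes over the sites. Thus $\FF_N(0,r;(e^\lambda P_1)^{\otimes N})=\FF_1(0,r;e^\lambda P_1)$, and the spins are i.i.d.\ under the corresponding law $\bP$. Restricting to $T_\nu$, we get
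\begin{equation}\label{e.upper}
\FF_N(0,r;P^\nu)\le\gamma_\nu(r).
\end{equation}
In view of \eqref{e.types} and \eqref{e.upper}, Theorem~\ref{t.main} follows if for each $\rho$ we find $\nu$, not depending on $r$, such that
\begin{equation}\label{e.lower}
\FF_N(0,r;P^\nu)\ge\gamma_\rho(r)-C\eta.
\end{equation}

Fix $\rho$ and $r$. In the definition of $\gamma_\rho$, we may set $\lambda=-\infty$ outside the support of $\rho$. The infimum is then attained, since $\FF_1(0,r;e^\lambda P_1)$ is within $C$ of $\log\int e^\lambda\,\d P_1$. At a minimizer $\lambda$, the spin has law $\rho$ under $\bP$. By \eqref{e.density} with $N=1$ and a translation of $y$, this reads
\[
\rho(\tau)=P_1(\tau)\,e^{\lambda(\tau)}\,\E\exp\Bigl(-\frac1K\sum_{l=0}^{K-1}X_l\bigl(y+x(\tau)\bigr)\Bigr).
\]
Here $|x(\tau)|\le C$, and so each $X_l$ is $C$-Lipschitz. It follows that the oscillation of $\lambda-\log(\rho/P_1)$ on the support of $\rho$ is at most $C$. Let $w(\nu):=\rho^{\otimes N}(T_\nu)$. If $w(\nu)>0$, then \eqref{e.restrict}, applied to $(e^\lambda P_1)^{\otimes N}$, gives $\FF_N(0,r;P^\nu)\ge\gamma_\rho(r)-e(\nu)$, where
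\[
e(\nu):=\frac KN\log\frac1{w(\nu)}+\int\log\frac\rho{P_1}\,\d(\nu-\rho)+C\sum_\tau|\nu(\tau)-\rho(\tau)|.
\]
This does not depend on $r$. When $\nu$ has law $w$, the three terms have means at most $Kn\log(N+1)/N$, zero, and $C\sqrt{n/N}$. By \eqref{e.errors}, some $\nu$ satisfies $e(\nu)\le C\eta$. This proves \eqref{e.lower} and Theorem~\ref{t.main}.

For Corollary~\ref{c.soft}, repeat the argument with $t=1$, $q=0$ and the extra weight $\exp(\frac N2\xi(N^{-1}\si\si^\top))$. On $T_\nu$, this weight adds the constant $\frac12\xi(\int\tau\tau^\top\d\nu)$ to the free energy. That constant changes by $O(\eta)$ under $\pi$, and by $O(\sum_\tau|\nu(\tau)-\rho(\tau)|)$ when $\nu$ is replaced by $\rho$. Both errors are already accounted for.

\section{Proof of the concavity property}\label{s.concave}

\subsection{An estimate for divergence-free fields}

\begin{lemma}\label{l.hormander}
Let $d\ge2$, and let $\mu=e^{-V}\d y$ be a probability measure on $\R^d$, with $V$ smooth and $\nabla^2V\ge\Pi$ for an orthogonal projection $\Pi$. Let $B$ be a symmetric matrix with $\Pi B=B$. Let $\varphi$ be a smooth function such that $M:=\nabla^2\varphi$ is bounded and uniformly positive definite. If $v\in C_c^\infty(\R^d;\R^d)$ satisfies $\operatorname{div}(e^{-V}v)=0$, then
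\[
\Bigl(\int v\cdot B\nabla\varphi\,\d\mu\Bigr)^2\le\int\tr(BMB)\,\d\mu\ \int v\cdot Mv\,\d\mu.
\]
\end{lemma}

\begin{proof}
Repeated indices are summed. Let $\dr_j^*:=\dr_jV-\dr_j$ be the adjoint of $\dr_j$ in $L^2(\mu)$. These operators commute with one another, and $[\dr_j,\dr_l^*]=\dr_j\dr_lV$. For a field $A$ of antisymmetric matrices, set $(\dr^*A)_i:=\dr_j^*A_{ij}$.

\smallskip
\emph{Step 1: a Bochner identity.} Let $A$ be smooth, antisymmetric and compactly supported. The tensor $\dr_jM_{ik}$ is symmetric in its three indices, so its contraction with an antisymmetric pair of indices vanishes. Two integrations by parts therefore give
\begin{align*}
\int\dr^*A\cdot M\dr^*A\,\d\mu&=\int A_{ij}M_{ik}\,\dr_j\dr_l^*A_{kl}\,\d\mu\\
&=\int\tr(A^\top MA\,\nabla^2V)\,\d\mu+\int M_{ik}\,\dr_lA_{ij}\,\dr_jA_{kl}\,\d\mu.
\end{align*}
Let $T_{aij}:=(M^{-1})_{al}\,\dr_lA_{ij}$. Equip $3$-tensors with the scalar product $(\cdot,\cdot)_M$ defined by $M^{\otimes3}$. The cyclic shift $(\omega T)_{lkb}:=T_{blk}$ is an isometry of order three. The last integrand above equals
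\[
M_{ik}M_{la}M_{jb}T_{aij}T_{bkl}=-(T,\omega T)_M=\tfrac12|T|_M^2-\tfrac16|S(A)|_M^2,
\]
where $S(A):=T+\omega T+\omega^2T$. Hence
\begin{equation}\label{e.bochner}
\int\tr(A^\top MA\,\nabla^2V)\,\d\mu\le\int\dr^*A\cdot M\dr^*A\,\d\mu+\frac16\int|S(A)|_M^2\,\d\mu.
\end{equation}
Let $f:=MAM$, viewed as a two-form. In the sum $\dr_af_{bc}+\dr_bf_{ca}+\dr_cf_{ab}$, the terms containing a derivative of $M$ cancel in pairs, by the symmetry of $\nabla^3\varphi$ and the antisymmetry of $A$. What remains is $(M^{\otimes3}S(A))_{abc}$. Thus, for any smooth antisymmetric $A$, we have $S(A)=0$ if and only if $f$ is closed.

\smallskip
\emph{Step 2: choice of a potential.} By the Poincar\'e lemma with compact support, in degree $d-1$, there is a smooth compactly supported antisymmetric $A$ with $e^{-V}v_i=-\dr_j(e^{-V}A_{ij})$, that is, $\dr^*A=v$. The antisymmetric fields in $L^2(\mu)$ that solve this equation in the sense of distributions thus form a nonempty closed affine space. From now on, let $A$ be its element that minimizes $\int A\cdot(MAM)\,\d\mu$, which is the square of an equivalent Hilbert norm.

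If $Z$ is a smooth, compactly supported, totally antisymmetric $3$-tensor, then $A'_{ij}:=\dr_l^*Z_{ijl}$ satisfies $\dr^*A'=0$. By minimality, $\int(MAM)\cdot A'\,\d\mu=0$. This says that $f=MAM$ satisfies $\d f=0$ in the sense of distributions. Moreover, $\d^*f=-Mv$, where $\d^*$ is the formal adjoint of the exterior derivative for the Riemannian metric $M$ and the measure $\mu$. The operator $\d\d^*+\d^*\d$ is elliptic with smooth coefficients. Therefore $f$ and $A$ are smooth, and $S(A)=0$.

Apply \eqref{e.bochner} to $\chi A$, where $\chi$ is a cutoff function equal to $1$ on the ball of radius $R$, with $|\nabla\chi|\le2/R$. For large $R$, both $\dr^*(\chi A)-v$ and $S(\chi A)$ are $O(|A|/R)$. Letting $R\to\infty$, we obtain
\begin{equation}\label{e.potential}
\int\tr(A^\top MA\,\nabla^2V)\,\d\mu\le\int v\cdot Mv\,\d\mu.
\end{equation}

\smallskip
\emph{Step 3: conclusion.} The field $\nabla\varphi$ grows at most linearly, so it belongs to $L^2(\mu)$. Integrating by parts, with the same cutoffs,
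\[
\int v\cdot B\nabla\varphi\,\d\mu=\int A\cdot(BM)\,\d\mu=\int(\Pi AM^{1/2})\cdot(BM^{1/2})\,\d\mu.
\]
By antisymmetry, $|\Pi AM^{1/2}|^2=\tr(A^\top MA\,\Pi)\le\tr(A^\top MA\,\nabla^2V)$. The lemma follows from \eqref{e.potential} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{t.concave}}
Indices with $w_i=0$ can be deleted, by sending $a_i$ to $-\infty$, and the case $n=1$ is trivial. Adding a random vector $Z$ to $Y+G^\CC$ changes $\WW$ by at most $\E\max_i|Z_i|$. So $\WW$ is continuous, and it suffices to consider positive definite $\CC$. For the same reason, we may add a small independent Gaussian vector to $Y$. Then $Y$ has a smooth positive log-concave density, and $u(a):=\E\max_i(a_i+Y_i)$ has bounded derivatives of every positive order.

Fix $\CC>0$ and a symmetric matrix $\dot\CC$. We will construct a smooth function $h$ near $0$ such that
\begin{equation}\label{e.barrier}
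h(s)\ge\WW(\CC+s\dot\CC),\qquad h(0)=\WW(\CC),\qquad h''(0)\le0.
\end{equation}
This implies concavity. Indeed, if $\WW$ were not concave on some segment, then after subtracting an affine function and $\ep s^2$, with $\ep>0$ small, it would have an interior minimum there. At that point, the function $h$ would satisfy $h''\ge2\ep$.

Let $a$ be a minimizer in the definition of $\WW(\CC)$. It exists because all the $w_i$ are positive. Write $\dot\CC=2\CC^{1/2}B_0\CC^{1/2}$, and let $g$ be a standard Gaussian vector in $\R^n$. For every $c\in\R^n$, the function
\[
h(s):=\E\,u\bigl(a+sc+\CC^{1/2}(I+2sB_0)^{1/2}g\bigr)-(a+sc)\cdot w
\]
has the first two properties in \eqref{e.barrier}. It remains to choose $c$.

Let $\mu=e^{-V}\d y$ be the law of $y=(g,Y)\in\R^{2n}$, let $\Pi$ be the projection onto the first $n$ coordinates, and let $B:=B_0\oplus0$. Set
\[
x_i:=(\CC^{1/2}e_i,e_i),\qquad\varphi(y):=\max_i(a_i+x_i\cdot y),\qquad b_i(y):=c_i+x_i\cdot By.
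\]
Let $\Omega_i$ be the convex polyhedron on which the index $i$ achieves the maximum. The $x_i$ are linearly independent, so $\Omega_i$ has nonempty interior and its facets are the sets $S_{ij}:=\Omega_i\cap\Omega_j$. Let $\mathsf s_{ij}$ be the surface measure on $S_{ij}$, let $n_{ij}:=(x_i-x_j)/|x_i-x_j|$ be the normal pointing into $\Omega_i$, and let $\mu_{ij}:=|x_i-x_j|^{-1}e^{-V}\mathsf s_{ij}$.

The derivative $\dr_iu$ is the probability that $i$ is the maximizing index. For $j\ne i$, the quantity $-\dr_j\dr_iu$ is the density of a tie between $i$ and $j$ at the maximum, and the rows of $\nabla^2u$ sum to zero. The chain rule thus gives
\begin{equation}\label{e.second}
h''(0)=\sum_{i<j}\int(b_i-b_j)^2\,\d\mu_{ij}-\mathsf T,\qquad\mathsf T:=\int\nabla\varphi\cdot B^2y\,\d\mu.
\end{equation}

Let $\varphi_\ep$ be the sum of $\ep|y|^2$ and a mollification of $\varphi$ at scale $\ep$. Lemma~\ref{l.hormander} applies to $\varphi_\ep$. By Gaussian integration by parts,
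\[
\int\tr(B\nabla^2\varphi_\ep B)\,\d\mu=\int\nabla\varphi_\ep\cdot B^2y\,\d\mu\xrightarrow[\ep\to0]{}\mathsf T.
\]
In particular, $\mathsf T\ge0$. In the sense of distributions, $\nabla^2\varphi_\ep$ converges to $\nabla^2\varphi=\sum_{i<j}|x_i-x_j|\,n_{ij}n_{ij}^\top\,\mathsf s_{ij}$. Hence, for every $v$ as in the lemma,
\[
\Bigl(\int v\cdot B\nabla\varphi\,\d\mu\Bigr)^2\le\mathsf T\sum_{i<j}\int\bigl(v\cdot(x_i-x_j)\bigr)^2\,\d\mu_{ij}.
\]
By the Riesz representation theorem, there exist $\omega_{ij}\in L^2(\mu_{ij})$ with
\begin{equation}\label{e.riesz}
\sum_{i<j}\int\omega_{ij}^2\,\d\mu_{ij}\le\mathsf T,
\end{equation}
such that the locally finite vector measure
\begin{equation}\label{e.measure}
B\nabla\varphi\,\d y+\sum_{i<j}\omega_{ij}\,n_{ij}\,\mathsf s_{ij}
\end{equation}
annihilates $e^{-V}v$ for every such $v$. In other words, it annihilates every divergence-free test field. By de Rham's theorem, it is the gradient of a distribution $b$. Since its gradient is a measure, $b$ is a locally integrable function.

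In the interior of $\Omega_i$, we have $\nabla b=Bx_i$. So there is $c\in\R^n$ such that $b=b_i$ almost everywhere on $\Omega_i$, for each $i$. The singular part of $\nabla b$ is then $\sum_{i<j}(b_i-b_j)n_{ij}\mathsf s_{ij}$. Comparing with \eqref{e.measure}, we find $\omega_{ij}=b_i-b_j$. For this choice of $c$, \eqref{e.second} and \eqref{e.riesz} give $h''(0)\le0$. \qed

\subsection{Proof of Proposition~\ref{p.concave}}
We approximate the cascade by a finite tree with log-concave noise. Let $P$ have finite support $\Sigma$. As above, we may assume that $Q$ has full support.

Consider the tree of depth $K-1$ in which every inner vertex has $k$ children. Write $\alpha|l$ for the ancestor at depth $l$ of a leaf $\alpha$. Attach to each vertex $v$ of depth $l\ge1$ a copy $y^v$ of $y_l$ and a standard Gumbel variable $\gb_v$. Attach to each pair $(\si,\alpha)$ a standard Gumbel variable $\gb_{\si,\alpha}$. All these variables are independent. Set
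\[
G(\si,\alpha):=\sum_{l=1}^{K-1}x_l(\si)\cdot y^{\alpha|l},\qquad Y(\si,\alpha):=\gb_{\si,\alpha}+\sum_{l=1}^{K-1}\frac{\gb_{\alpha|l}}{\zeta_l},
\]
and, for $b\in\R^\Sigma$,
\[
U_k(\theta,b):=\E\max_{\si,\alpha}\bigl(b(\si)+Y(\si,\alpha)+G(\si,\alpha)\bigr).
\]
The vector $Y$ is log-concave, and the covariance of $G$ is linear in $\theta$. Apply Theorem~\ref{t.concave}, with $w$ the product of $Q$ and the uniform measure on the leaves. By convexity and invariance under the automorphisms of the tree, the infimum defining $\WW$ can be restricted to vectors that do not depend on $\alpha$. Thus $\inf_b\{U_k(\theta,b)-\int b\,\d Q\}$ is concave in $\theta$.

We claim that there are constants $c_k$, depending only on $k$ and $K$, such that for every $a\in\R^\Sigma$,
\begin{equation}\label{e.tree}
\lim_{k\to\infty}\Bigl(U_k\bigl(\theta,Na+\log P-\tfrac12|x|^2\bigr)-c_k\Bigr)=N\FF(\theta;e^{Na}P).
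\end{equation}
It suffices to treat $a=0$. Recall that, for real numbers $u_i$ and $\zeta>0$,
\[
\max_i\bigl(u_i+\zeta^{-1}\gb_i\bigr)=\zeta^{-1}\log\sum_ie^{\zeta u_i}+\zeta^{-1}\gb',
\]
where $\gb'$ is again a standard Gumbel variable. We apply this identity conditionally, from the leaves to the root. Up to an additive constant, the maximum becomes $Z_0+K\gb'$, where $Z_{K-1}=X_{K-1}$ at each leaf, and
\[
e^{\zeta_lZ_{l-1}}=\frac1k\sum_{i=1}^k\omega_i\,e^{\zeta_lZ_l^{(i)}}\qquad(1\le l<K).
\]
The sum runs over the children of a vertex. The $\omega_i$ are i.i.d., independent of the Gaussian variables and of the $Z_l^{(i)}$, and distributed as $\exp(\zeta_l\gb/\zeta_{l+1})$ divided by its mean. This mean is finite because $\zeta_l<\zeta_{l+1}$.

Suppose that $e^{\zeta_{l+1}Z_l}\to e^{\zeta_{l+1}X_l}$ in $L^1$ as $k\to\infty$, which is trivial for $l=K-1$. Then also $e^{\zeta_lZ_l}\to e^{\zeta_lX_l}$ in $L^1$. The conditional law of large numbers gives $e^{\zeta_lZ_{l-1}}\to e^{\zeta_lX_{l-1}}$ in $L^1$. By induction, $Z_0\to X_0$ in probability, and the positive part of $Z_0$ is uniformly integrable. Jensen's inequality gives $Z_{l-1}\ge k^{-1}\sum_i(Z_l^{(i)}+\zeta_l^{-1}\log\omega_i)$, so the negative part of $Z_0$ is bounded in $L^2$. This proves \eqref{e.tree}.

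Subtract $N\int a\,\d Q$ from the functions in \eqref{e.tree}. They become convex functions of $a$ modulo constants, and the limit is coercive. Their infima therefore converge. Since $\int|x|^2\,\d Q$ is linear in $\theta$, we conclude that $\Gamma(\cdot,Q)$ is concave.

Finally, let $P$ be a homogeneous probability measure. Let $\pi$ take finitely many values and move points by at most $\eta\sqrt N$, and let $P':=\pi_\#P$. By \eqref{e.jensen} and \eqref{e.homog}, for every $a$,
\[
\FF(\theta;e^{Na\circ\pi}P)\ge\FF(\theta;P)+\int a\,\d P',
\]
with equality for $a=0$. By \eqref{e.move}, the concave function $\Gamma(\cdot,P')$ built from the reference measure $P'$ converges to $\FF(\cdot\,;P)$ as $\eta\to0$. \qed

\section{Proof of the concentration estimate}\label{s.conc}

We prove Proposition~\ref{p.conc}. Add a term $h\cdot\si$ to $X_K$, with $h\in\R^{D\times N}$. For $j\le l$, the effect on $X_l$ is that of translating $z_j$ by $\Delta_j^{-1/2}h$. At $h=0$, the gradient of $X_l$ in $h$ is $m_l$. Let $A_l$ be the Hessian, and let $\|\cdot\|$ denote the operator norm. Differentiating the recursion gives
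\begin{equation}\label{e.hessian}
A_{K-1}=\Cov_{K-1}(\si),\qquad A_l=\bE_lA_{l+1}+\zeta_{l+1}\Cov_l(m_{l+1}).
\end{equation}
By induction, $A_l\ge\zeta_{l+1}\Cov_l(\si)$.

\subsection{The Hessians are small on average}
We show that
\begin{equation}\label{e.sum}
\sum_{l=1}^{K-1}\bE\|A_l\|\le3N.
\end{equation}
Let $l\le K-2$, let $e$ be a unit top eigenvector of $A_l$, and let $Z:=e\cdot\Delta_{l+1}^{-1/2}z_{l+1}$. Given $(y_1,\ldots,y_l)$, the density of $z_{l+1}$ with respect to the Gaussian measure is proportional to $e^{\zeta_{l+1}X_{l+1}}$. Integration by parts and \eqref{e.hessian} give
\[
\Cov_l(Z,e\cdot m_{l+1})=\|A_l\|,\qquad\Var_l(Z)=e\cdot\Delta_{l+1}^{-1}e+\zeta_{l+1}\|A_l\|\le\frac NK+\|A_l\|.
\]
By the Cauchy--Schwarz inequality,
\[
\bE_l|m_{l+1}-m_l|^2\ge\frac{\|A_l\|^2}{N/K+\|A_l\|}\ge\|A_l\|-\frac NK.
\]
The expectations of the left sides sum to at most $N$, and $\|A_{K-1}\|\le N$. This proves \eqref{e.sum}.

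Let $U_l:=N^{-1}\si m_l^\top$. Conditioning on $(y,\si)$ for the first term below, and on $(y_1,\ldots,y_l)$ for the second, we get
\[
\bE|R_l-U_l|^2+\bE|U_l-N^{-1}m_lm_l^\top|^2\le\frac{2D}N\,\bE\|\Cov_l(\si)\|.
\]
We bound $\|\Cov_l(\si)\|$ by $N$ for $l<J$, and by $K\|A_l\|/J$ for $l\ge J$. By \eqref{e.sum},
\begin{equation}\label{e.thermal}
\bigl\la\bE|R-U|^2+\bE|U-N^{-1}mm^\top|^2\bigr\ra\le C/J.
\end{equation}

\subsection{Conditioning on the configuration}
By \eqref{e.density}, the law of $y$ given $\si$ is log-concave, with a potential whose Hessian is $I+K^{-1}\sum_{l<K}\nabla^2X_l$. The Brascamp--Lieb inequality \cite{BL} states that $\Var f\le\E[\nabla f\cdot(\nabla^2V)^{-1}\nabla f]$ under a probability density $e^{-V}$ with $\nabla^2V>0$.

Split $\{1,\ldots,K-1\}$ into $J$ intervals of length $J$. Let $\mathcal I$ be one of them, and let $S:=\sum_{l\in\mathcal I}\nabla^2X_l$. Given $e\in\R^{D\times N}$, which may depend on $\si$, let $\tilde e$ be the vector whose $z_1$ component is $\Delta_1^{-1/2}e$ and whose other components vanish. Then $e\cdot m_l=\tilde e\cdot\nabla X_l$, and so
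\begin{align*}
\Var\Bigl(\sum_{l\in\mathcal I}e\cdot m_l\Bigm|\si\Bigr)&\le\bE\bigl[S\tilde e\cdot(I+S/K)^{-1}S\tilde e\bigm|\si\bigr]\\
&\le K\,\bE[\tilde e\cdot S\tilde e\mid\si]\le K|e|^2\sum_{l\in\mathcal I}\bE\bigl[\|A_l\|\bigm|\si\bigr].
\end{align*}
Each entry of $U_l$ is of the form $e\cdot m_l$, with $|e|^2\le1/N$ and $e$ independent of $l$. Let $U_{\mathcal I}:=J^{-1}\sum_{l\in\mathcal I}U_l$. By \eqref{e.sum},
\[
\sum_{\mathcal I}\bE\bigl|U_{\mathcal I}-\bE[U_{\mathcal I}\mid\si]\bigr|^2\le3D^2K/J^2\le C.
\]
Moreover, $\bE|U_l-U_j|^2\le N^{-1}(\bE|m_l|^2-\bE|m_j|^2)$ for $j\le l$, so that
\[
\sum_{\mathcal I}\max_{l\in\mathcal I}\bE|U_l-U_{\mathcal I}|^2\le1.
\]
These two bounds give $\la\bE|U-\bE[U\mid\si]|^2\ra\le CJ/K\le C/J$. By \eqref{e.thermal}, the same bound holds for $R-\bE[R\mid\si]$, and also for the antisymmetric part of $R$. Proposition~\ref{p.conc} follows. \qed

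\section{Proof of Theorem~\ref{t.general}(ii)}\label{s.general}

In the absence of symmetry, we cut $P$ into pieces on which the free energy is almost concave. Fix $\eta\in(0,1)$, and set $J:=\lceil1/\eta\rceil$ and $\delta:=\eta/K$. Let $\Theta_1$ be the compact convex set of points of $\Theta$ within distance $1$ of $\Theta_0$. Constants denoted by $C'$ may depend on $\eta$ as well, but not on $N$ or $P$. We say that a nonzero measure $P$ is \emph{$\ep$-concave} if, for all $\theta,\theta'\in\Theta_1$ and $u\in[0,1]$,
\begin{equation}\label{e.epconcave}
(1-u)\FF(\theta;P)+u\FF(\theta';P)\le\FF((1-u)\theta+u\theta';P)+\ep.
\end{equation}

\smallskip
\emph{Step 1.} We show that there exist $\ep>0$ and $N_0$ such that every $\ep$-concave $P$ with $N\ge N_0$ satisfies
\begin{equation}\label{e.good}
|F_N(t,q;P)-\mathsf H_N(t,q;P)|\le C\eta.
\end{equation}

Let $\theta=(s,r)\in\Theta_0$ with $s>0$. Let $e$ be a direction with $|e|\le C'$, along which $s$ varies by $e_0$ and $\Delta_l$ varies by a symmetric matrix $E_l$. We assume that $e_0=0$ or $s=t$. For $|u|\le1/C'$, we realize the model at $\theta+ue$ by replacing $\sqrt s$ with $\sqrt{s+ue_0}$, and $\Delta_l^{1/2}$ with
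\[
\bigl(I+u\Delta_l^{-1/2}E_l\Delta_l^{-1/2}\bigr)^{1/2}\Delta_l^{1/2}.
\]
By rotation invariance, the choice of square root does not affect $\FF$. The new vector $x^u$ equals $x+u\dot x+O(C'u^2\sqrt N)$, and $X_K$ changes by $W=(x^u-x)\cdot(y-x)-\frac12|x^u-x|^2$. By \eqref{e.ibp},
\[
N^{-1}\bE[W\mid\si]\ge u\Lambda(\si)-C'u^2,\qquad\Lambda(\si):=N^{-1}\bE[\dot x\cdot(y-x)\mid\si],
\]
and $\bE\Lambda=\nabla\FF(\theta)\cdot e$. Now \eqref{e.jensen} and Jensen's inequality give
\begin{equation}\label{e.semiconvex}
\FF(\theta+ue)-\FF(\theta)+C'u^2\ge\frac KN\log\bE e^{Nu\Lambda/K}\ge u\nabla\FF(\theta)\cdot e.
\end{equation}

Set $u:=\sqrt\ep$. First let $\theta'\in\Theta_0$ and $e:=\theta'-\theta_0$. By \eqref{e.epconcave},
\[
\FF(\theta_0-ue)+u\FF(\theta')\le(1+u)(\FF(\theta_0)+\ep).
\]
Combined with \eqref{e.semiconvex} at $\theta_0$, with $-u$ in place of $u$, this gives condition (b) of Lemma~\ref{l.criterion} with error $C'\sqrt\ep$.

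Next take $e_0=0$, $E_j=E$ with $|E|\le1$, and $E_l=0$ for $l\ne j$. By \eqref{e.ibp},
\[
\Lambda(\si)=-\frac1{2K}\sum_{l\ge j}E\cdot p_l(\si).
\]
Let $\Lambda'$ be an independent copy of $\Lambda$. Adding \eqref{e.semiconvex} for $u$ and for $-u$, and using \eqref{e.epconcave}, we get
\[
\frac KN\log\bE e^{Nu(\Lambda-\Lambda')/K}\le C'\ep.
\]
Since $\Lambda-\Lambda'$ is symmetric, it follows that $u\,\bE|\Lambda-\Lambda'|\le C'\ep+KN^{-1}\log2$. Varying $j$ and $E$, we obtain $\bE|p_l(\si)-\bar p_l|\le C'\sqrt\ep$ for every $l$, provided that $N\ge1/\ep$. If also $N\ge K/\delta$, then Proposition~\ref{p.conc} gives condition (a) with error $C/J+C'\sqrt\ep$. For $\ep$ small enough, Lemma~\ref{l.criterion} yields \eqref{e.good}.

\smallskip
\emph{Step 2.} We show that if $P$ is not $\ep$-concave, then there exist a Borel set $A$ and $\theta,\theta'\in\Theta_1$ such that
\begin{equation}\label{e.split}
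\FF(\theta;P|_A)\le\FF(\theta;P)-\frac\ep2,\qquad\FF(\theta';P|_{A^c})\le\FF(\theta';P)-\frac\ep2.
\end{equation}
By \eqref{e.move}, it suffices to prove this for finitely supported $P$, with $\ep$ in place of $\ep/2$. Let $\theta,\theta',u$ violate \eqref{e.epconcave}. The function $a\mapsto\FF(\theta;e^{Na}P)$ is convex and nondecreasing, and it commutes with the addition of constants. By convex duality, it equals $\max_Q\{\Gamma(\theta,Q)+\int a\,\d Q\}$. The minimax theorem and Proposition~\ref{p.concave} then give
\begin{align*}
&\inf_a\bigl\{(1-u)\FF(\theta;e^{Nua}P)+u\FF(\theta';e^{-N(1-u)a}P)\bigr\}\\
&\qquad=\max_Q\bigl\{(1-u)\Gamma(\theta,Q)+u\Gamma(\theta',Q)\bigr\}\le\FF((1-u)\theta+u\theta';P).
\end{align*}
Hence there exists $a$ such that
\[
(1-u)\bigl[\FF(\theta;e^{Nua}P)-\FF(\theta;P)\bigr]+u\bigl[\FF(\theta';e^{-N(1-u)a}P)-\FF(\theta';P)\bigr]<-\ep.
\]
Adding a constant to $a$ does not change the left side, and we choose this constant so that the two brackets are equal. Both are then smaller than $-\ep$, and the set $A=\{a\ge0\}$ has the required property.

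\smallskip
\emph{Step 3.} We iterate the splitting. Choose $C_0$, independent of $N$, such that for every nonzero finite measure $P'$, the quantities $F_N(t,q;P')$, $\mathsf H_N(t,q;P')$ and $\FF(\theta;P')$ for $\theta\in\Theta_1$ are all within $C_0$ of $N^{-1}\log P'(\B_N)$. Let $P$ be a probability measure. Call a set $A$ \emph{light} if $P(A)<e^{-3C_0N}$. Starting from $\B_N$, use Step 2 to split every piece $A$ that is not light and for which $P|_A$ is not $\ep$-concave.

By \eqref{e.deriv}, there is a finite set $\mathcal N\subseteq\Theta_1$, independent of $N$ and of the measure, such that moving from any $\theta\in\Theta_1$ to the nearest point of $\mathcal N$ changes $\FF$ by at most $\ep/8$. Consider
\[
\sum_{\theta\in\mathcal N}\FF(\theta;P|_A).
\]
Each term is monotone in $A$. By \eqref{e.split}, the sum decreases by at least $\ep/4$ when we pass from a piece to either of its two parts. It is at most $C_0|\mathcal N|$ initially, and at least $-4C_0|\mathcal N|$ on sets that are not light. The procedure therefore ends with a partition $(A_j)$ into at most $k_0$ pieces, where $k_0$ does not depend on $N$ or $P$. Every piece is light or $\ep$-concave.

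\smallskip
\emph{Step 4.} Let $N$ be large. On a light piece, $F_N$ and $\mathsf H_N$ are at most $-2C_0$, while $F_N(t,q;P)\ge-C_0$. On the other pieces, \eqref{e.good} applies. Therefore
\begin{equation}\label{e.oneside}
\max_j\mathsf H_N(t,q;P|_{A_j})\le F_N(t,q;P)+C\eta.
\end{equation}
Some piece has mass at least $1/k_0$, so $\max_jF_N(t,q;P|_{A_j})$ is attained on a piece that is not light. By \eqref{e.max}, \eqref{e.good} and the monotonicity of $\mathsf H_N$ in the measure,
\[
F_N(t,q;P)\le\mathsf H_N(t,q;P)+C\eta.
\]
This last bound is unchanged when $P$ is multiplied by a constant, so it holds for all finite measures. Fix $k\ge k_0$, and apply it to the pieces of an arbitrary partition $(A'_1,\ldots,A'_k)$. By \eqref{e.max} again, for $N$ large enough,
\[
F_N(t,q;P)\le\max_j\mathsf H_N(t,q;P|_{A'_j})+C\eta.
\]
Since $\eta$ is arbitrary, this and \eqref{e.oneside} prove the theorem. \qed

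\section{Two counterexamples}\label{s.counter}

\subsection{The partition is needed}\label{s.two}
Let $D=1$ and $\xi(a)=a^2$. Let $P$ give mass $e^{-N/2}$ to the origin and the remaining mass to $(1,\ldots,1)$. By \eqref{e.deriv} and \eqref{e.max}, uniformly on bounded sets of parameters,
\[
\lim_{N\to\infty}F_N(t,q;P)=-\frac12\min\Bigl(t+\int_0^1q,\ 1\Bigr).
\]
Thus $F_N(1,0;P)\to-\frac12$. On the other hand, $\HH_1\ge\LL_1$, and
\[
\lim_{N\to\infty}\LL_1[F_N(0,\cdot\,;P)](0)=\inf_{p\in\QQ(1)}\Bigl\{-\min\Bigl(\int_0^1p,\frac12\Bigr)+\frac12\int_0^1p^2\Bigr\}=-\frac38.
\]

\subsection{Proof of Theorem~\ref{t.counter}}
We say that $f$ is a viscosity solution of the equation in \eqref{e.hj} if $\bar f(t,q):=-f(2t,2q)$ is a Lipschitz viscosity solution of $\dr_t\bar f=\int_0^1\xi(\dr_q\bar f)$ in the sense of \cite{CX}. This class is stable under forward translations in time and under the addition of constants. We use only the following two known facts.

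\smallskip
(V1) Let $P_N$ be probability measures on $\{|\si|^2=N\}$ such that $F_N(0,\cdot\,;P_N)$ converges pointwise to a function $g$. Then there is a unique viscosity solution $f^g$ with initial condition $g$, and $\limsup_NF_N(t,q;P_N)\le f^g(t,q)$ for every $(t,q)$. This is the bound of \cite{M23}, in the form of \cite[Theorems~4.7 and~4.14]{CX}.

(V2) Two viscosity solutions that are ordered at time $0$ remain ordered at all times. This is the comparison principle of \cite{CX}.

\smallskip
Let $n$ be a large integer, $D:=n+2$ and $t:=\log n$. In this proof, $C$ denotes a universal constant. Let $P^{(1)}$ be the uniform measure on the unit vectors $(e_j+e_{n+2})/\sqrt2$, $1\le j\le n$; we call $j$ the color of the spin. Let $P^{(2)}:=\delta_{e_{n+1}}$ and $P_1:=\frac12(P^{(1)}+P^{(2)})$. For $a\in\R^{D\times D}$, set
\[
a_1:=2\sum_{j\le n}a_{jj},\qquad a_2:=a_{n+1,n+1},\qquad a_3:=2a_{n+2,n+2},
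\]
and
\[
\xi(a):=\bigl(a_2^2+a_3^2+4a_2a_3^2\bigr)+50a_1a_2.
\]
This function has the required form. Accordingly, $H_N=H^0+H^1$ with $H^0$ and $H^1$ independent. The field $H^0$ depends only on the set of sites that carry a colored spin. If this set has $\lambda N$ elements, then the variances of $H^0$ and $H^1$ are $N\xi_0(\lambda)$ and $50N\lambda(1-\lambda)$, where
\[
\xi_0(\lambda):=1+2\lambda(1-\lambda)(2\lambda-1).
\]
Since $\xi_0(1/4)=13/16<1$, mixing the two kinds of spins is favorable at short times. By time $t$ the colors have frozen, and the term $50a_1a_2$ cancels this advantage. We will see that the viscosity solution keeps it.

\smallskip
\emph{Step 1: the free energy.} We show that
\begin{equation}\label{e.ce.upper}
\lim_{N\to\infty}F_N(t,0;P_1^{\otimes N})\le-\frac t2+12\sqrt t.
\end{equation}
The limit exists by Theorem~\ref{t.main}. By \eqref{e.max}, it suffices to bound the free energy restricted to each of the $N+1$ values of $\lambda$. The expected maximum of $m$ centered Gaussian variables with variances at most $v$ is at most $\sqrt{2v\log m}$. As $\xi_0\le2$, we get $\E\max\sqrt tH^0\le2N\sqrt t$.

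If $\lambda\ge1/2$, then $\xi_0(\lambda)\ge1$. By Jensen's inequality, the field $H^1$ together with its self-overlap term contributes at most $0$. This gives the bound $-t/2+2\sqrt t$.

If $\lambda<1/2$, there are at most $2^Nn^{\lambda N}$ configurations, and so
\[
N^{-1}\E\max\sqrt tH^1\le\sqrt{100\,t\lambda(\log2+\lambda t)}\le10\sqrt t+10\lambda t.
\]
The self-overlap term is $\frac t2(\xi_0(\lambda)+50\lambda(1-\lambda))\ge\frac t2(1+23\lambda)$. This proves \eqref{e.ce.upper}.

\smallskip
\emph{Step 2: the viscosity solution.} Let $\psi_i:=F_1(0,\cdot\,;P^{(i)})$, $g:=\frac14\psi_1+\frac34\psi_2$ and $s:=t/50$. For any two configurations in the support of $(P^{(i)})^{\otimes N}$, the function $\xi$ of their overlap equals $1$. Restricting to these configurations, we get, for $i=1,2$ and every $q$,
\[
F_N(t-s,q;P_1^{\otimes N})\ge\psi_i(q)-\frac{t-s}2-\log2.
\]
By (V1), it follows that $f(t-s,\cdot)\ge g-\frac{t-s}2-\log2$. By (V2),
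\begin{equation}\label{e.restart}
f(t,0)\ge f^g(s,0)-\frac{t-s}2-\log2.
\end{equation}

Now let $P_N$ be the product of $\lfloor N/4\rfloor$ copies of $P^{(1)}$ and $N-\lfloor N/4\rfloor$ copies of $P^{(2)}$. Then $F_N(0,\cdot\,;P_N)\to g$. On the support of $P_N$, the field $H^0$ is constant and $H^1$ is a sum of independent one-site terms. Hence (V1) gives
\[
f^g(s,0)\ge-\frac{13s}{32}+\frac14\E\log Z,\qquad Z:=\frac1n\sum_{j=1}^ne^{\sqrt v\,g_j-v/2},
\]
where $v:=50\cdot\frac34s=\frac34\log n$ and the $g_j$ are independent standard Gaussian variables. We have $\E Z=1$ and $\E Z^2\le2$. By the Paley--Zygmund inequality, $Z\ge1/2$ with probability at least $1/8$. The Gaussian Poincar\'e inequality gives $\Var(\log Z)\le v$, and therefore $\E\log Z\ge-\log2-\sqrt{8v}$. Inserting this into \eqref{e.restart}, we obtain
\[
f(t,0)\ge-\frac t2+\frac{3t}{1600}-C\sqrt t.
\]
For $n$ large enough, this is strictly larger than the right side of \eqref{e.ce.upper}. \qed

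\end{document}
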